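\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{alg}[thm]{Algorithm}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\yb}{\mathbf{y}}
\newcommand{\eb}{\mathbf{e}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Recognizing iterates of birational maps}
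\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm that decides whether one birational self-map of a
variety is an iterate of another, in characteristic zero and in any
dimension. This solves the power problem for Cremona groups. It follows
that one can decide whether $\varphi^N(u)=v$ for some $N$ when $\varphi$ is
an endomorphism of a finitely generated field, commutative algebra or linear
group in characteristic zero. In the main case the exponent is read off at a
place of the function field that the map fixes. The place is never computed.
Tropical geometry and Sard's theorem bound the exponent for all such places
at once.
\end{abstract}

\maketitle

\section{Introduction}

\noindent The power problem in a group asks whether a given element is a
power of another. We solve it for groups of birational transformations.

\begin{thm}\label{t:main}
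There is an algorithm that, given birational self-maps $f$ and $g$ of an
irreducible variety over $\overline\QQ$, computes the set of integers $N$
with $f^N=g$.
\end{thm}

The theorem applies to the Cremona groups and to the groups of polynomial
automorphisms in every dimension. It also solves a problem that appears in
several fields under different names. Given an endomorphism $\varphi$ and two
elements $u,v$, is $\varphi^N(u)=v$ for some $N$? For vector spaces this is
the orbit problem of Kannan and Lipton~\cite{KL}. For difference fields it is
the equivalence problem that underlies symbolic summation~\cite{Karr,AB}. For
groups it is Brinkmann's problem~\cite{Brinkmann}.

\begin{thm}\label{t:orbit}
There is an algorithm that, given $A$, an endomorphism $\varphi$ of $A$ and
$u,v\in A$, computes $\{N\ge0:\varphi^N(u)=v\}$, whenever $A$ is
\begin{enumerate}
\item a finitely generated field of characteristic zero,
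\item a finitely generated commutative $\QQ$-algebra, or
\item a finitely presented group that is linear over a field of
characteristic zero.
\end{enumerate}
\end{thm}

Such a set is empty, a single integer, or an infinite arithmetic progression,
so it has a finite description. In (3) no representation has to be supplied.
Applied to generators of a function field, (1) extends Theorem~\ref{t:main}
to dominant rational maps over all finitely generated fields of
characteristic zero.

An obvious plan for Theorem~\ref{t:main} is to compute iterates of $f$ until
their degree exceeds that of $g$. This needs an effective lower bound for
$\deg f^N$, and no fixed number of iterates reveals whether the degrees grow
at all.

\begin{example}
For $\lambda\in\QQ_{>0}$ let $f(x,y)=(x+1,\,y(x+\lambda)/x)$. Then
\[
f^N(x,y)=\Big(x+N,\ y\prod_{i=0}^{N-1}\frac{x+\lambda+i}{x+i}\Big).
\]
If $\lambda$ is not an integer, the product has degree $N$. If $\lambda$ is
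an integer, it has degree $\min(N,\lambda)$. So maps of bounded and of
unbounded degree growth occur in one family, and their degree sequences agree
for arbitrarily long.
\end{example}

Our algorithm does not determine the degree growth of $f$. We work with the
automorphisms $\sigma=f^*$ and $\tau=g^*$ of the function field $K$, and
compute a bound for any $N$ with $\sigma^N=\tau$. In
Section~\ref{s:reduce} we show that either such a bound comes from a linear
recurrence or an abelian variety, or a power of $\sigma$ fixes a place of
$K$. For Cremona transformations there always is a fixed place. At such a
place $N$ appears as a ratio of valuations, as the exponent relating two
residues, or as a residue itself. The place is unknown, and it may be far from
divisorial. The main point of the paper is that in each of the three cases $N$
is nevertheless tied to a computable finite set or curve
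(Section~\ref{s:place}). This rests on a maximum principle, which controls
the differentials of all of $\sigma^0,\dots,\sigma^N$ by those at the two
ends (Lemma~\ref{l:max}). The steps are assembled in
Algorithm~\ref{a:main}. Theorem~\ref{t:orbit} is deduced from
Theorem~\ref{t:main} in Section~\ref{s:orbits}.

\subsection*{Earlier work and neighbouring problems}
Kannan and Lipton solved the power and orbit problems for rational
matrices~\cite{KL}. Their result has been extended to several commuting
matrices~\cite{BBCIL} and to matrices over $\QQ(X)$~\cite{HR}. For Cremona
groups, Cornulier proved that the word problem is solvable~\cite{Cornulier}.
Xie's algorithm approximates dynamical degrees~\cite{Xie}, and so bounds $N$
for maps of exponential degree growth. Cantat and Xie showed that an
unbounded degree sequence tends to infinity~\cite{CX}, but their quantitative
estimate concerns $\max_{j\le N}\deg f^j$ and does not bound $N$. We know of
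no earlier solution of the power problem in dimension three or more.

Brinkmann's problem has been solved for free groups~\cite{Brinkmann,Logan,CD1}
and for related classes, such as virtually free groups~\cite{Carvalho} and
free-abelian times free groups~\cite{CD2}. In symbolic summation, the
equivalence problem is solved for $\Pi\Sigma$-fields~\cite{Karr}, and Du and
Wei compute spread sets of multivariate polynomials for a class of linear
automorphisms~\cite{DW}. Corollary~\ref{c:spread} does this for all
polynomial automorphisms.

Theorem~\ref{t:orbit} concerns orbits of functions. It does not decide
whether one \emph{point} lies in the orbit of another under a polynomial map.
That problem is at least as hard as the Skolem problem~\cite{MMK}, although
periodicity of a point is decidable~\cite{Whang}. We also do not treat
positive characteristic or membership in abelian subgroups of higher rank,
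and we make no claim about running times.

\section{Orbits and iterates}\label{s:orbits}

Fields and algebras are given by generators and relations, and homomorphisms
by the images of the generators. We freely use the standard algorithms for
algebraic relations, subfield membership, degrees of extensions, primary
decomposition, coherent cohomology and resolution of singularities. We write
$k=\overline\QQ$, and $h$ for the absolute logarithmic height on $k$. In this
section we assume Theorem~\ref{t:main}.

\begin{proof}[Proof of Theorem~\ref{t:orbit}(1)]
Subfields of $A$ are finitely generated. So we can find $j$ such that
$L=\QQ(u,\varphi u,\dots,\varphi^ju)$ contains $\varphi^{j+1}u$, and then
$\varphi(L)\subseteq L$. We test whether $\varphi^iu\mapsto\varphi^iv$,
$0\le i\le j$, defines an endomorphism $\tau$ of $L$. If not, there is no
solution. If so, $\varphi^N(u)=v$ is equivalent to $\varphi^N|_L=\tau$. This
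forces $[L:\varphi L]^N=[L:\tau L]$, which leaves at most one candidate
unless both maps are automorphisms of $L$.

In the remaining case let $F$ be the algebraic closure of $\QQ$ in $L$ and
$e=[F:\QQ]$. Then $\varphi^e$ is the identity on $F$. For each $0\le r<e$ we
have to solve $(\varphi^e)^{N'}=\tau\varphi^{-r}$. There is no solution
unless the right side is the identity on $F$. In that case both sides extend
to $k$-automorphisms of the field $L\otimes_Fk$, and Theorem~\ref{t:main}
applies.
\end{proof}

By intersecting solution sets we can treat tuples $u,v$ as well.

\begin{lemma}\label{l:reduced}
Theorem~\ref{t:orbit} holds for tuples in a reduced finitely generated
commutative $\QQ$-algebra $R$.
\end{lemma}

\begin{proof}
Compute $s$ with $I=\ker\varphi^s=\ker\varphi^{s+1}$. The ring $R/I$ is
reduced and $\varphi$ is injective on it. Every minimal prime of $R/I$ is
therefore the preimage under $\varphi$ of a minimal prime, so taking
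preimages permutes the minimal primes. A power $\varphi^e$ then induces an
endomorphism of the fraction field of each component. Applying part (1) to
these fields, for each class of $N$ modulo $e$, we compute
$T=\{N:\varphi^Nu\equiv v\bmod I\}$. If $T$ is finite, we test its elements.
Otherwise $\varphi^au\equiv\varphi^bu\bmod I$ for some $a<b$, and hence
$\varphi^{a+s}u=\varphi^{b+s}u$. Then the orbit of $u$ is finite and we list
it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:orbit}(2) and (3)]
For $m\ge1$ let $R_m$ be the reduced coordinate ring of the scheme of
$m$-dimensional representations of $A$. Each $a\in A$ gives a matrix $a_m$
over $R_m$, and $\varphi$ induces an endomorphism $\varphi_m$ of $R_m$ with
$\varphi_m(a_m)=\varphi(a)_m$.

The map $a\mapsto a_m$ is injective if $A$ has a faithful $m$-dimensional
representation over a field of characteristic zero. Such a representation
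exists in (3) by assumption. In (2), primary decomposition embeds $A$ in a
finite product of Artinian local rings. Each of them is finite-dimensional
over a coefficient field, which embeds in $\CC$, and we take the sum of the
regular representations. In particular equality in $A$ is decidable: we
search for a derivation from the relations and for an $m$ that separates the
two elements.

By Lemma~\ref{l:reduced} we can compute
$T_m=\{N:\varphi_m^N(u_m)=v_m\}$, which contains the solution set. We search
in parallel for an $m$ with $T_m$ finite and for a repetition in the orbit of
$u$. Either finding determines the solution set. One of the searches ends,
because if $a\mapsto a_m$ is injective and $T_m$ is infinite, then the orbit
of $u$ is finite.
\end{proof}

\begin{remark}
For a fixed finitely generated linear group in characteristic zero, a finite
presentation is not needed. The ring $R_m$ of a faithful degree $m$ is
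finitely generated and can be built into the algorithm.
\end{remark}

\begin{cor}\label{c:spread}
Given an automorphism $\varphi$ of $\QQ[x_1,\dots,x_n]$ and nonzero
polynomials $p,q$, one can compute
$\{N\ge0:\varphi^N(p)\in\QQ^\times q\}$.
\end{cor}

\begin{proof}
Put $r=\varphi(p)/p$. Every solution satisfies $\varphi^N(r)=\varphi(q)/q$.
If this equation has finitely many solutions, we test them. Otherwise we find
$e\ge1$ with $\varphi^er=r$. Then $\varphi^e$ fixes $s=\varphi^e(p)/p$, so
$s^jp=\varphi^{ej}(p)$ is a polynomial for all $j\in\ZZ$. Hence $s$ is
constant, and it suffices to test $0\le N<e$.
\end{proof}

\section{Reducing to the case of a fixed place}\label{s:reduce}

From now on $K$ is a finitely generated extension of $k$ of transcendence
degree $n$, and $\sigma,\tau$ are $k$-automorphisms of $K$.

\begin{defn}
An \emph{exponent bound} for $(\sigma,\tau)$ is an integer $B$ such that
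every $N\ge0$ with $\sigma^N=\tau$ satisfies $N\le B$. A \emph{place} of $K$
is a valuation ring $\cO$ of $K$ that contains $k$ and has residue field $k$.
It is \emph{fixed} by $\sigma$ if $\sigma(\cO)=\cO$.
\end{defn}

An exponent bound for $(\sigma^m,\tau^m)$ is also one for $(\sigma,\tau)$.

Invariant valuations are a familiar tool in algebraic dynamics~\cite{FJ}. The
following existence statement combines the holomorphic Lefschetz
theorem~\cite{AtiyahBott} with Zariski's compactness of the space of
valuations. We include the argument in the form that we need.

\begin{lemma}\label{l:lefschetz}
Let $k\subseteq F\subseteq K$ be a subfield on which $\sigma$ is the
identity. Suppose that $K$ is the function field of a smooth projective
geometrically connected $F$-variety $Y$ with $H^i(Y,\cO_Y)=0$ for all $i>0$.
Then $\sigma$ fixes a place of $K$.
\end{lemma}

\begin{proof}
We work over $\overline F$ and put $K'=K\otimes_F\overline F$ and
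$d=\dim Y$. Let $S\subset K'$ be finite. After blowing up $Y$, which does not
change $H^i(Y,\cO_Y)$, all elements of $S$ are morphisms $Y\to\PP^1$. Choose
a smooth projective $Z$ and birational morphisms $p,q\colon Z\to Y$ such that
$q\circ p^{-1}$ induces $\sigma$.

We claim that $p(z)=q(z)$ for some closed point $z$. The Hodge class of the
diagonal in $H^d(Y\times Y,\Omega^d_{Y\times Y})$ vanishes on the complement
of the diagonal. So does its image $\delta$ in
$H^d(Y\times Y,\mathrm{pr}_1^*\Omega_Y^d)$. By the K\"unneth formula and the
hypothesis, $\delta=\mathrm{pr}_1^*\eta$ for some
$\eta\in H^d(Y,\Omega^d_Y)$. Restricting to $Y\times\{\text{point}\}$ shows
that $\eta$ is the class of a point, so $\eta\ne0$. Since
$Rp_*\cO_Z=\cO_Y$, the class $(p,q)^*\delta=p^*\eta$ is nonzero in
$H^d(Z,p^*\Omega^d_Y)$. Hence the image of $(p,q)$ meets the diagonal.

Let $\cO'$ be a valuation ring of $K'$ dominating $\cO_{Z,z}$. For $x\in S$,
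the morphisms $x$ and $\sigma x$ from $Z$ to $\PP^1$ agree at $z$. So either
both lie outside $\cO'$, or both lie in $\cO'$ and have the same residue. For
each $x$ this is a closed condition on the valuation rings containing
$\overline F$, which form a compact subset of $\{0,1\}^{K'}$. Hence some
$\cO'$ satisfies it for all $x\in K'$. Then $\sigma$ preserves $\cO'\cap K$
and acts trivially on its residue field. Composing with any $k$-valued place
of that residue field gives a fixed place.
\end{proof}

A translation of infinite order on an elliptic curve has no power that fixes
a place, so further cases are needed. For a birational self-map $f$ of a
normal variety $Z\subset\PP^r$ with hyperplane section $H$, put
$\deg f=f^*H\cdot H^{\dim Z-1}$.

\begin{defn}\label{d:cert}
A \emph{certificate} for $\sigma$ is one of the following.
\begin{enumerate}
\item[(a)] An integer $m\ge1$ together with $F$ and $Y$ that satisfy the
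hypotheses of Lemma~\ref{l:lefschetz} for $\sigma^m$.
\item[(b)] A normal projective variety $Z\subset\PP^r$ and an embedding
$k(Z)\subseteq K$ such that $\sigma$ induces a birational self-map $f$ of
$Z$, this map is an isomorphism in codimension one, and the sequence
$(\deg f^j)_{j\ge0}$ is not periodic.
\item[(c)] An integer $m\ge1$, an abelian variety $A$ over $k$, a point
$P\in A(k)$ of infinite order, and $\pi\in A(K)$ with $\sigma^m\pi=\pi+P$.
\end{enumerate}
\end{defn}

If $K$ is rational over $k$, then $m=1$, $F=k$, $Y=\PP^n$ is a certificate.
A reader who only needs Cremona groups can go on to Section~\ref{s:place}.

\begin{prop}\label{p:exists}
Every $\sigma$ has a certificate.
\end{prop}

\begin{proof}
Let $F\subseteq K$ be the function field of the base of the maximal
rationally connected fibration~\cite[IV.5]{Kollar}. It is stable under
$\sigma$. The generic fibre has a smooth projective model $Y$ that is
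geometrically rationally connected, so $H^i(Y,\cO_Y)=0$ for $i>0$. If
$\sigma$ has finite order on $F$, we obtain a certificate of type (a).

Otherwise the base has positive dimension, and it is not
uniruled~\cite[Corollary~1.4]{GHS}. A non-uniruled variety has a normal
projective model $Z$ on which every birational self-map is an isomorphism in
codimension one~\cite[Lemma~4.4 and Corollary~4.7]{PS}. Let $f$ be the map of
$Z$ induced by $\sigma$. If $(\deg f^j)$ is not periodic, we obtain a
certificate of type (b).

If it is periodic, it is bounded. By Weil's regularization
theorem (\cite{Weil}, see also~\cite{CX}), there is then a smooth projective
model $Z'$ of $Z$ on which $f$ is an automorphism and $f^m\in\Aut^0(Z')$ for
some $m\ge1$. As $Z'$ is not uniruled, $\Aut^0(Z')$ has no affine subgroup of
positive dimension, so it is an abelian variety. By the theorem of Nishi and
Matsumura~\cite{Matsumura}, an abelian variety acting faithfully on $Z'$ acts
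on the Albanese variety of $Z'$ by translations, through a homomorphism with
finite kernel. Since $f$ has infinite order, the Albanese map is a
certificate of type (c).
\end{proof}

\begin{prop}\label{p:easy}
A certificate for $\sigma$ can be found algorithmically. From one of type (b)
or (c) one can compute an exponent bound for $(\sigma,\tau)$.
\end{prop}

\begin{proof}
Certificates consist of finite data, so we can enumerate all candidates and
run the verifications in parallel. It suffices that the verification of a
correct certificate terminates. For type (a), and for the geometric
conditions in (b) and (c), this is a matter of Gr\"obner bases, once the
relevant isomorphisms and group laws are included in the data. The two
remaining conditions are handled below.

In type (b), strict transform by $f$ acts invertibly on the group of Weil
divisors of $Z$ modulo algebraic equivalence. This group is a quotient of the
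N\'eron--Severi group of a resolution $\tilde Z$, so its rank is at most
$\rho=\dim H^1(\tilde Z,\Omega^1)$. The degree is a linear form on it. Hence
$d_j=\deg f^j$ satisfies a linear recurrence of order at most $\rho$, and we
compute the minimal one from $d_0,\dots,d_{2\rho-1}$. Let $s$ be its order,
$C$ its companion matrix and $x=(d_0,\dots,d_{s-1})$. The matrix $C$ is
invertible, and the sequence is periodic exactly when $C$ has finite order,
which is decidable. If it is not periodic, the vectors $C^jx$ are distinct.
If $\tau$ does not preserve $k(Z)$, it is not a power of $\sigma$. Otherwise
it induces a map $g$ of $Z$, and $\sigma^N=\tau$ implies
\[
C^Nx=(\deg g,\ \deg gf,\ \dots,\ \deg gf^{s-1}).
\]
The algorithm of Kannan and Lipton~\cite{KL} finds the only possible $N$.

In type (c), fix a symmetric very ample line bundle on $A$. Its canonical
height $\hat h$ can be computed to any precision, by Tate's limit and
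explicit formulas for duplication. So we can verify that $\hat h(P)>0$. If
$\sigma^N=\tau$, then $Q=\tau^m\pi-\pi$ equals $NP$. Thus $Q\in A(k)$ and
$N^2=\hat h(Q)/\hat h(P)$, which gives the bound.
\end{proof}

\section{The case of a fixed place}\label{s:place}

It remains to find an exponent bound when $\sigma$ fixes a place. Call a pair
$(\cO,N)$ a \emph{witness} if $\cO$ is a place fixed by $\sigma$, $N\ge1$ and
$\sigma^N=\tau$. The algorithms of this section receive only $\sigma$, $\tau$
and elements of $K$. Their output is valid for all witnesses.

For a witness we write $\mm$ for the maximal ideal, $v$ for the valuation,
and $\bar x\in k$ for the residue of $x\in\cO$. Since $\sigma$ is $k$-linear,
$\overline{\sigma x}=\bar x$. On the value group $\Gamma$, which has rational
rank at most $n$, the map $\sigma$ acts by an order-preserving automorphism.
On the $n$-dimensional $K$-vector space $\Omega_{K/k}$ it acts semilinearly,
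by $\sigma(x\,dy)=\sigma(x)\,d(\sigma y)$.

\begin{lemma}[Maximum principle]\label{l:max}
Let $(\cO,N)$ be a witness and $\omega\in\Omega_{K/k}$. Then all
$\sigma^j\omega$ with $0\le j\le N$ lie in the $\cO$-module generated by
$\sigma^i\omega$ and $\tau\sigma^i\omega$ for $0\le i\le n$.
\end{lemma}

\begin{proof}
There is a relation $\sum_{i=0}^nc_i\sigma^i\omega=0$ with $c_i\in\cO$, not
all in $\mm$. Let $r$ be the largest index for which $c_r$ is a unit, and let
$M=\sum_{j=0}^{N+n}\cO\,\sigma^j\omega$. Apply $\sigma^l$ to the relation,
for $0\le l\le N$. This does not change which coefficients are units. So in
$M/\mm M$ the element $\sigma^{l+r}\omega$ is a combination of the
$\sigma^j\omega$ with $l\le j<l+r$. By induction, all $\sigma^j\omega$ with
$j\le N+r$ lie in the span of $\omega,\dots,\sigma^{r-1}\omega$ in
$M/\mm M$. The remaining generators of $M$ have the form
$\tau\sigma^i\omega$. Now apply Nakayama's lemma.
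\end{proof}

We will apply this to $\omega=\dlog z=dz/z$, and therefore put
\[
S(z)=\{\sigma^iz,\ \tau\sigma^iz:0\le i\le n\}\quad\text{for }z\in K^\times,
\qquad S(0)=\emptyset.
\]

For a finite set $S\subset K^\times$ one can compute a \emph{log model}. This
is a smooth projective model $Y$ of $K$ with a simple normal crossing divisor
$D$, such that each $s\in S$ is a morphism $Y\to\PP^1$ whose zeros and poles
lie in $D$. The \emph{strata} are the connected components of the sets of
points that lie on exactly a given collection of components of $D$. There are
finitely many, and they are smooth.

A place $\cO$ has a centre $c\in Y(k)$, which lies in a stratum $W$. Choose
local parameters $t_1,\dots,t_n$ at $c$ such that $D$ is given by
$t_1\cdots t_r=0$. Let $\Lambda\subset\Omega_{K/k}$ be the free $\cO$-module
with basis
\[
\dlog t_1,\ \dots,\ \dlog t_r,\ dt_{r+1},\ \dots,\ dt_n.
\]
Each $s\in S$ is a monomial in $t_1,\dots,t_r$ times a unit of $\cO_{Y,c}$.
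This gives the following two facts.
\begin{enumerate}
\item[(L1)] We have $\dlog s\in\Lambda$. For $i\le r$, the coefficient of
$\dlog t_i$ in $\dlog s$ has residue $\ord_{t_i}(s)$.
\item[(L2)] If $s$ is a unit of $\cO$, then $s(c)=\bar s\ne0,\infty$. So
$\ord_{t_i}(s)=0$ for $i\le r$, and $s$ is regular and nowhere zero on $W$.
The residues of the coefficients of $dt_{r+1},\dots,dt_n$ in $\dlog s$ are
the coordinates of the covector $\dlog(s|_W)$ at $c$.
\end{enumerate}

We now show in three steps that, for large $N$, the action of $\sigma$ on
leading terms is severely restricted. The first step begins by confining
unknown exponents with a tropical variety, as is done for binomials in ideals
in~\cite{JKK}. Here a tropical hypersurface suffices.

\begin{prop}\label{p:value}
Given $z\in K^\times$, one can compute $B$ such that $v(\sigma z)=v(z)$ for
every witness with $N>B$.
\end{prop}

\begin{proof}
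Compute nonzero polynomials over $k$ that vanish at
$(z,\sigma z,\dots,\sigma^nz)$ and at $(z,\tau z,\dots,\tau^nz)$. In a
vanishing sum, two terms have the same value. Hence $\gamma=v(z)$ satisfies
$p(\sigma)\gamma=0$ and $q(\tau)\gamma=0$, where $p,q\in\ZZ[T]$ are nonzero
polynomials from a computable finite list. Their coefficient vectors are
differences of exponent vectors of the two relations.

Let $V=\QQ[\sigma]\gamma\subseteq\Gamma\otimes\QQ$. Every eigenvalue
$\lambda$ of $\sigma$ on $V$ is a nonzero root of $p$, and $\lambda^N$ is a
root of $q$. Since $h(\lambda^N)=Nh(\lambda)$, all eigenvalues are roots of
unity once $N$ exceeds a computable bound. They are then all equal to $1$.
Indeed, suppose that $\Phi_d(\sigma)\delta=0$ for some $\delta\in V$ and a
cyclotomic polynomial $\Phi_d$ with $d>1$. Then $\sigma^d\delta=\delta$, so
$\sigma\delta=\delta$ because $\sigma$ preserves the order. Hence
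$\Phi_d(1)\delta=0$ and $\delta=0$. We conclude that $(\sigma-1)^n\gamma=0$.

Put $z_0=z$ and $z_{i+1}=\sigma z_i/z_i$, so that $v(z_n)=0$. Suppose that
$v(z_1)\ne0$. Then $v(z_i)\ne0=v(z_{i+1})$ for some $1\le i<n$. Put
\[
u=z_i,\qquad a=\frac{\sigma u}{u},\qquad
u'=\frac{\tau z_{i-1}}{z_{i-1}}=\prod_{j=0}^{N-1}\sigma^ju .
\]
Then
\[
\dlog u'-N\dlog u=\sum_{0\le l<j<N}\sigma^l\dlog a .
\]
By Lemma~\ref{l:max} this is an $\cO$-linear combination of the forms
$\dlog s$ with $s\in S(a)$, and all these $s$ are units. Take a log model for
$S(a)\cup\{u,u'\}$. By (L1) and (L2), $\ord_E(u')=N\ord_E(u)$ for every
component $E$ of $D$ through the centre. As $u$ is not a unit,
$\ord_E(u)\ne0$ for one of them. Hence $N\le\max_E|\ord_E(u')|$. The model
and this maximum depend only on $\sigma$, $\tau$, $z$ and $i$, and we take
$B$ at least as large as all these maxima.
\end{proof}

\begin{prop}\label{p:multiplier}
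Given $z\in K^\times$, one can compute $B$ and $e\ge1$ such that, for every
witness with $N>B$, the element $\sigma z/z$ is a unit whose residue is an
$e$-th root of unity.
\end{prop}

\begin{proof}
Put $a=\sigma z/z$, $b=\tau z/z$ and $\varepsilon=\sigma a/a-1$. By
Proposition~\ref{p:value} we may assume that $a$ is a unit, with residue
$\alpha$ say. Then $\varepsilon\in\mm$, and $b=\prod_{j<N}\sigma^ja$ is a
unit with residue $\alpha^N$. Take a log model for
$S(\varepsilon)\cup\{a,b\}$. We have
\[
\dlog b-N\dlog a=\sum_{0\le l<j<N}\sigma^l\dlog(1+\varepsilon).
\]
This is zero if $\varepsilon=0$. Otherwise
$\dlog(1+\varepsilon)=\frac{\varepsilon}{1+\varepsilon}\dlog\varepsilon$, and
Lemma~\ref{l:max} and (L1) show that the sum lies in $\mm\Lambda$. By (L2),
the point $(c,N)$ lies in the closed set
\[
Z_W=\{(x,\nu)\in W\times\mathbb A^1:\ \dlog b-\nu\dlog a
\text{ vanishes on }T_xW\}.
\]

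Compute the irreducible components $Z$ of $Z_W$ for all strata $W$ on which
$a$ and $b$ are regular and nowhere zero. If $\nu$ is constant on $Z$, then
$Z$ accounts for at most one value of $N$, which we exclude by enlarging $B$.
Suppose that $\nu$ is not constant. On the smooth locus of $Z$ we have
$\dlog b=\nu\dlog a$. Differentiating gives $d\nu\wedge da=0$, and then also
$d\nu\wedge db=0$. So $a$ and $b$ are algebraic over $k(\nu)$ in $k(Z)$. By
elimination and taking norms, we compute nonzero $G,G'\in\ZZ[\nu,T]$ with
$G(\nu,a)=G'(\nu,b)=0$ on $Z$. We exclude the finitely many $N$ for which
$G(N,T)$ or $G'(N,T)$ is the zero polynomial.

For the remaining witnesses, $G(N,\alpha)=G'(N,\alpha^N)=0$ gives a
computable constant $C$ with
\[
[\QQ(\alpha):\QQ]\le C,\qquad Nh(\alpha)=h(\alpha^N)\le C(1+\log N).
\]
By the theorems of Northcott and Kronecker, we can compute a positive lower
bound for the height of nonzero algebraic numbers of degree at most $C$ that
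are not roots of unity. So for $N$ beyond a computable bound, $\alpha$ is one
of the finitely many roots of unity of degree at most $C$.
\end{proof}

\begin{prop}\label{p:unipotent}
Given $y\in K$ with $w=\sigma y-y\ne0$, one can compute $B$ such that
$\sigma w/w\notin1+\mm$ for every witness with $N>B$.
\end{prop}

\begin{proof}
Put $\varepsilon=\sigma w/w-1$ and $R=(\tau y-y)/w$. Consider a witness with
$\varepsilon\in\mm$. Then
\[
R=\sum_{j=0}^{N-1}\frac{\sigma^jw}{w}
 =\sum_{j=0}^{N-1}\ \prod_{l=0}^{j-1}(1+\sigma^l\varepsilon)
\]
is a unit with residue $N$. So there is no such witness if $R=0$. Otherwise
take a log model for $S(\varepsilon)\cup\{R\}$. The form $dR$ is an
$\cO$-linear combination of the forms $d(\sigma^l\varepsilon)$ with $l<N$. If
$\varepsilon\ne0$, these equal
$\sigma^l\varepsilon\cdot\sigma^l\dlog\varepsilon$, and they lie in
$\mm\Lambda$ by Lemma~\ref{l:max} and (L1). In any case $dR\in\mm\Lambda$. By
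(L2), the differential of $R|_W$ vanishes at $c$, so $N=R(c)$ is a critical
value of $R|_W$. By Sard's theorem $R$ has finitely many critical values on
each stratum on which it is regular, and they can be computed by elimination.
\end{proof}

Apply Proposition~\ref{p:multiplier} to $\sigma y-y$. If the root of unity is
$1$, then Proposition~\ref{p:unipotent} bounds $N$. If not, we can replace
$\sigma$ by a power, but this changes $\sigma y-y$ and may produce a new root
of unity. The last lemma shows that this cannot go on for long. It is a
Newton polygon argument, of the kind used by Grigoriev and Singer~\cite{GS}
for the exponents of series that solve a differential equation.

\begin{lemma}\label{l:tower}
Let $\cO$ be a place fixed by $\sigma$, let $y\in K$, and let
$P\in k[T_0,\dots,T_n]$ be a nonzero polynomial of degree $d$ that vanishes
at $\yb=(y,\sigma y,\dots,\sigma^ny)$. Let $m_1\mid m_2\mid\dots\mid m_{L+1}$
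be positive integers. Suppose that for $1\le j\le L$ the element
$\delta_j=\sigma^{m_j}y-y$ is nonzero, and that $\sigma\delta_j/\delta_j$ is
a unit whose residue $\alpha_j$ satisfies
$\alpha_j^{m_j}\ne1=\alpha_j^{m_{j+1}}$. Then $L\le d(n+1)$.
\end{lemma}

\begin{proof}
The $\alpha_j$ are distinct, since $\alpha_i^{m_j}=1\ne\alpha_j^{m_j}$ for
$i<j$. For $j<L$, the element $\delta_{j+1}$ is the sum of the
$\sigma^{im_j}\delta_j$ with $0\le i<m_{j+1}/m_j$. So
$\eta_j=\delta_{j+1}/\delta_j$ has residue $\sum_i\alpha_j^{im_j}=0$.

For a nonzero polynomial $G\in K[T]$, where $T=(T_0,\dots,T_n)$, divide $G$
by a coefficient of least value and reduce modulo $\mm$. The result
$\ini(G)\in k[T]$ is defined up to a scalar. It does not change if $\sigma$
is applied to the coefficients of $G$. For $\eb\in\cO^{n+1}$ and
$0\ne\eta\in\mm$ we have
\begin{equation}\label{e:mult}
\deg\ini\big(G(\eb+\eta T)\big)\le\mult_{\bar\eb}\ini(G).
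\end{equation}
To see this, scale $G$ so that it reduces to $\ini(G)$, and let $\mu$ be the
multiplicity on the right. Then $G(\eb+T)$ has coefficients in $\cO$, and one
coefficient in degree $\mu$ is a unit. After the substitution
$T\mapsto\eta T$, it has smaller value than all coefficients in higher
degrees.

Put $G_j(T)=P(\yb+\delta_jT)$ and $Q_j=\ini(G_j)$. As $G_j(0)=0$, we have
$1\le\deg Q_j\le d$. Let $j<L$ and $\rho=\sigma^{m_j}$. Then
$\rho\yb=\yb+\delta_j\eb_j$, where $\eb_j=(\sigma^i\delta_j/\delta_j)_i$ has
residue $\bar\eb_j=(1,\alpha_j,\dots,\alpha_j^n)$. Thus
\[
G_j(\eta_jT)=G_{j+1}(T),\qquad
G_j(\eb_j+\eta_jT)=P(\rho\yb+\delta_{j+1}T).
\]
The last polynomial arises from $G_{j+1}$ by applying $\rho$ to the
coefficients and multiplying $T$ by the unit
$\delta_{j+1}/\rho\delta_{j+1}$. So its initial form has the same degree as
$Q_{j+1}$, and \eqref{e:mult} gives
\[
\deg Q_{j+1}\le\mult_0Q_j\qquad\text{and}\qquad
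\deg Q_{j+1}\le\mult_{\bar\eb_j}Q_j .
\]
In particular the degrees do not increase.

Suppose that $\deg Q_{j+1}=\deg Q_j=s$. By the first inequality $Q_j$ is
homogeneous. It is therefore the initial form of the degree $s$ part of
$P(\yb+T)$, which depends only on $s$. By the second inequality
$Q_j(\bar\eb_j+T)$ is homogeneous too, so it equals $Q_j(T)$. If one degree
occurred for $n+2$ indices $j$, then a single nonconstant form would be
invariant under translation by $n+1$ of the vectors $\bar\eb_j$. These are
linearly independent by Vandermonde's determinant, so this is impossible in
characteristic zero. Hence each of the $d$ possible degrees occurs at most
$n+1$ times.
\end{proof}

\begin{thm}\label{t:place}
Suppose that $\sigma$ fixes a place of $K$. Given $\sigma$, $\tau$ and
$y\in K$, one can compute either an integer $M\ge1$ with $\sigma^My=y$ or an
exponent bound for $(\sigma,\tau)$.
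\end{thm}

\begin{proof}
Compute a relation $P$ as in Lemma~\ref{l:tower}, and put $L=d(n+1)+1$ and
$m_1=1$. For $j=1,\dots,L$ proceed as follows. If
$\delta_j=\sigma^{m_j}y-y$ is zero, return $M=m_j$. Otherwise let $B_j,e_j$
be the output of Proposition~\ref{p:multiplier} for $z=\delta_j$, and put
$m_{j+1}=m_je_j$. Let $B_j'$ be the output of Proposition~\ref{p:unipotent}
for the pair $(\sigma^{m_j},\tau^{m_j})$ and the element $y$.

If no $\delta_j$ vanishes, we return the maximum $B$ of $0$ and all
$B_j,B_j'$. Suppose that $\sigma^N=\tau$ with $N>B$, and let $\cO$ be a fixed
place. Then $(\cO,N)$ is a witness for $(\sigma,\tau)$ and for each
$(\sigma^{m_j},\tau^{m_j})$. By the choice of $B_j$, each
$\sigma\delta_j/\delta_j$ is a unit whose residue satisfies
$\alpha_j^{m_{j+1}}=1$. By the choice of $B_j'$, the residue $\alpha_j^{m_j}$
of $\sigma^{m_j}\delta_j/\delta_j$ is not $1$. This contradicts
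Lemma~\ref{l:tower}.
\end{proof}

\section{Algorithm}

We now put the steps together. Running the following algorithm for
$(f^*,g^*)$ and for $((f^{-1})^*,g^*)$ proves Theorem~\ref{t:main}.

\begin{alg}\label{a:main}$ $\\
\textbf{Input:} A field $K=k(y_1,\dots,y_s)$ and $k$-automorphisms
$\sigma,\tau$ of $K$.\\
\textbf{Output:} The set $\{N\ge0:\sigma^N=\tau\}$.
\begin{enumerate}
\item Find a certificate for $\sigma$ (Propositions~\ref{p:exists}
and~\ref{p:easy}).
\item If it has type \textup{(b)} or \textup{(c)}, compute an exponent bound
$B$ by Proposition~\ref{p:easy} and go to step \textup{(5)}.
\item If it has type \textup{(a)}, then $\sigma^m$ fixes a place by
Lemma~\ref{l:lefschetz}. Apply Theorem~\ref{t:place} to
$(\sigma^m,\tau^m)$ and each $y_i$. If one of these calls returns an exponent
bound $B$, go to step \textup{(5)}.
\item Otherwise the calls return integers $M_i$, and $\sigma^M=\id$ for
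$M=mM_1\cdots M_s$. Return the set of all $N\ge0$ that are congruent modulo
$M$ to some $0\le r<M$ with $\sigma^r=\tau$.
\item Return the set of all $0\le N\le B$ with $\sigma^N=\tau$.
\end{enumerate}
\end{alg}

\end{document}
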